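# The circular maximal theorem on the Heisenberg group and the endpoint spherical maximal estimate on all two-step groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jeon and Kim proved the restricted weak type endpoint estimate for the horizontal spherical maximal operator on the Heisenberg groups $\mathbb H^n$, $n\ge2$. We extend it to every two-step nilpotent group of horizontal dimension $d\ge3$, and to all smooth convex surfaces of nonvanishing curvature. We also settle the case of circles, $d=2$: the circular maximal operator on $\mathbb H^1$ is bounded on $L^p$ if and only if $p>2$.

## 1. Introduction

Let $d\ge2$ and let $G=\mathbb R^d\times\mathbb R^m$ have the group law
$$(x,u)(y,v)=(x+y,\;u+v+B(x,y)),$$
where $B$ is any skew-symmetric bilinear map. The Heisenberg group $\mathbb H^n$ is the case $d=2n$, $m=1$, $B$ nondegenerate.

Let $\Sigma\subset\mathbb R^d$ be the boundary of a bounded convex domain containing $0$. Assume that $\Sigma$ is smooth with nonvanishing Gaussian curvature, and let $\mu$ be its normalized surface measure. Put
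$$A_tf(g)=\int_\Sigma f\big(g\cdot(t\omega,0)\big)\,d\mu(\omega),\qquad Mf=\sup_{t>0}|A_tf|,\qquad p_d=\frac d{d-1}.$$
Other convolution conventions amount to replacing $\Sigma$ by $-\Sigma$ or $B$ by $-B$.

### Previous results

* For Euclidean spheres, $M$ is bounded on $L^p$ exactly when $p>p_d$ (Stein [S1], Bourgain [B2]). It is of restricted weak type $(p_d,p_d)$ if $d\ge3$ [B1], but not if $d=2$ (Seeger, Tao and Wright [STW]).
* On $\mathbb H^n$, $n\ge2$, the operator was introduced by Nevo and Thangavelu [NeT]. The sharp range $p>p_d$ is due to Müller and Seeger [MS] and to Narayanan and Thangavelu [NaT].
* Ryu and Seeger [RS] obtained the sharp range $p>p_d$ for all $G$ and $\Sigma$ with $d\ge3$. They proved the endpoint estimate for $t$ in a compact interval and asked whether it holds for $M$.
* Jeon and Kim [JK] answered this question for spheres in $\mathbb H^n$, $n\ge2$.
* On $\mathbb H^1$, bounds for finite $p$ were known only for Heisenberg-radial functions (Beltran, Guo, Hickman and Seeger [BGHS]; Lee and Lee [LL]). The general problem is posed in [RS] and [RoS], and is recorded as open in the papers [K] and [R] of October and November 2026.

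### New results

**Theorem 1.** *Let $d\ge3$. For every $G$ and $\Sigma$ as above, $M$ maps $L^{p_d,1}(G)$ to $L^{p_d,\infty}(G)$.*

**Theorem 2.** *Let $G=\mathbb H^1$ and $\Sigma=S^1$. Then $M$ is bounded on $L^p(\mathbb H^1)$ if and only if $p>2$. It is not of restricted weak type $(2,2)$.*

If $d=2$, then $G$ is abelian or is $\mathbb H^1\times\mathbb R^{m-1}$. So for spheres, on every $G$ and for every $d\ge2$, the operator $M$ is bounded on $L^p$ exactly when $p>p_d$. It is of restricted weak type $(p_d,p_d)$ exactly when $d\ge3$.

We prove the maximal inequalities for $f\in C_c^\infty$. They extend by positivity in the usual way.

### Tools

Besides textbook material, the positive results use two published theorems.

**Theorem A** (Lee [L], Vargas [V]). *Let $\mathcal Eg(x)=\int g(\alpha,\beta)e^{ix\cdot(\alpha,\beta,\alpha\beta)}d\alpha\,d\beta$. Let $S,S'\subset\mathbb R^2$ be compact rectangles whose projections to each coordinate axis are disjoint. If $q>5/3$ and $g,g'$ are supported in $S,S'$, then*
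$$\|\mathcal Eg\,\mathcal Eg'\|_{L^q(\mathbb R^3)}\le C_{q,S,S'}\|g\|_2\|g'\|_2 .$$

**Theorem B** (Tao and Wright [TW, Theorem 1.10], with a finite covering). *Let $\pi_1,\pi_2$ be smooth submersions from a manifold $N$, with one-dimensional fibres. Let $W,V$ be nowhere vanishing vector fields tangent to the respective fibres. Suppose that $W,V$ and their iterated brackets span every tangent space. Let $N_0\subset N$ be compact and $1<s<\infty$. Then, for all $r<s$ sufficiently close to $s$,*
$$\int_{N_0}|F_1\circ\pi_1|\,|F_2\circ\pi_2|\lesssim\|F_1\|_r\|F_2\|_{s'}.$$

### Method

The space-time frequencies of the circular means on $\mathbb H^1$ lie near a doubly ruled cone in $\mathbb R^4$. Section 2 proves a decoupling inequality with one term for each ruling. It uses the broad–narrow method of Bourgain and Guth [BG] and the cylinder approximation of Pramanik and Seeger [PS]. Related decouplings for the saddle appear in [GMO] and [DW].

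The first ruling corresponds to short arcs of the circle, and its term gains directly. The second term is controlled by an average along curves in a five-dimensional phase space. Section 3 shows that Theorem B applies to this average. That computation was suggested by the twistor distributions of split-signature geometry [AN]. Section 4 deduces a local smoothing estimate.

Section 5 is independent of Sections 2–4 and treats general $G$. It adapts Jeon and Kim's Calderón–Zygmund decomposition at a raised height, using balls that do not depend on the central frequency. Section 6 proves both theorems.

**In Sections 2–4, $p=7/2$.** We write $\mathbb T=\mathbb R/2\pi\mathbb Z$.

## 2. Decoupling along two rulings

Write points of $\mathbb R^4$ with $\zeta_0>0$ as
$$\zeta=(\zeta_0,\zeta_1,\zeta_2,\zeta_3)=r(1,\alpha,\beta,\alpha\beta+h).$$
Let $\Gamma(\Delta)=\{1\le r\le2,\ \alpha,\beta\in[0,1],\ |h|\le\Delta\}$. For $s,s'>0$, the map
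$$(r,\alpha,\beta,h)\mapsto\big(r,\ s(\alpha-\alpha_0),\ s'(\beta-\beta_0),\ ss'h\big)\tag{2.1}$$
is linear in $\zeta$.

For dyadic intervals $I,J\subset[0,1]$, let $P_I$ and $Q_J$ be the Fourier projections to $\{\alpha\in I\}$ and $\{\beta\in J\}$. These sets are intersections of two half-spaces, so the projections are uniformly bounded on $L^p$. If $\widehat U$ is supported in $\{1\le\zeta_0\le2\}$, then
$$\sum_{|I|=a}\|P_IU\|_p^p+\sum_{|J|=b}\|Q_JU\|_p^p\le C\|U\|_p^p\tag{2.2}$$
with an absolute constant.

To see this, take $m\in C_c^\infty((\frac12,3)\times\mathbb R)$ equal to $1$ on $[1,2]\times[0,2]$. Put $m_I(\zeta)=m(\zeta_0,(\zeta_1-\zeta_0\inf I)/a)$. These multipliers have bounded overlap and are Fourier transforms of measures of bounded mass. Interpolation between $L^2$ and $L^\infty$ gives $\sum_I\|m_I(D)U\|_p^p\lesssim\|U\|_p^p$, and $P_IU=P_Im_I(D)U$. The argument for $Q_J$ is the same.

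**Proposition 2.1.** *Let $a,b\le1$ be powers of $2$, and let $U\in L^2$ have Fourier support in $\Gamma(ab)$. For every $\varepsilon>0$,*
$$\|U\|_p^p\le C_\varepsilon(ab)^{-\varepsilon}a^{-5/4}\Big(\sum_{|I|=a}\|P_IU\|_p^p+\sum_{|J|=b}\|Q_JU\|_p^p\Big).$$

What matters below is that $5/4<p-2$.

*Proof.* We will choose powers of two $H\ge4$ and $R\ge8H$ depending only on $\varepsilon$. Splitting into $R$ slabs by half-space multipliers and dilating, we may assume that $1\le r\le1+1/R$ on the Fourier support. For such $U$, let $N(a,b)$ be the best constant in front of the parenthesis. Hölder's inequality gives
$$N(a,b)\le\min(a^{1-p},b^{1-p}).\tag{2.3}$$
Now suppose $a,b\le1/R$.

*Step 1: a pointwise decomposition.* For dyadic squares $S=I\times J$ of side $1/H$, put $U_S=P_IQ_JU$. Call two squares *transverse* if their projections to each axis are neither equal nor adjacent.

At a given point, let $S_*$ maximize $|U_S|$. Then $U$ is the sum over the at most three columns and three rows around $S_*$, minus the at most nine squares counted twice, plus the squares transverse to $S_*$. For the last ones, $|U_S|\le|U_SU_{S_*}|^{1/2}$. Hence
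$$|U|\le3\max_I|P_IU|+3\max_J|Q_JU|+9\max_S|U_S|+H^2\max_{S,S'\text{ transverse}}|U_SU_{S'}|^{1/2}.$$
Using (2.2) on the third term, we get
$$\|U\|_p^p\le C\sum_{|I|=1/H}\|P_IU\|_p^p+C\sum_{|J|=1/H}\|Q_JU\|_p^p+C_H\sum_{S,S'\text{ transverse}}\int|U_SU_{S'}|^{p/2},\tag{2.4}$$
where $C$ is absolute.

*Step 2: the transverse terms.* We claim that
$$\int|U_SU_{S'}|^{p/2}\le C_HR^{5/4}\sum_{|I|=1/R}\|P_IU\|_p^p.\tag{2.5}$$
Freeze the variable dual to $\zeta_0$. Let $v,v',v_I$ be the functions on $\mathbb R^3$ obtained from $U_S,U_{S'},P_IU_S$, where $|I|=1/R$.

Tile $\mathbb R^3$ by cubes of side $R$. For each cube, let $\omega$ be a translated $R$-dilate of a fixed Schwartz function, with $|\omega|\ge1$ on the cube and Fourier support in the ball of radius $1/R$.

Since $|r-1|\le1/R$ and $|h|\le1/R$, the Fourier supports of $\omega v$ and $\omega v'$ lie in $\{|\zeta_3-\zeta_1\zeta_2|\le C/R\}$, above the $1/(4H)$-enlargements of $S$ and $S'$. Slice this set into vertical translates of the saddle. Theorem A with $q=p/2=7/4$, Minkowski's inequality and Cauchy–Schwarz give
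$$\|\omega^2vv'\|_{p/2}\le C_HR^{-1}\|\omega v\|_2\|\omega v'\|_2 .$$
The Fourier support of $\omega v_I$ lies in $\{\operatorname{dist}(\zeta_1,I)\le2/R\}$. By Plancherel and Hölder,
$$\|\omega v\|_2^p\lesssim\Big(\sum_I\|\omega v_I\|_2^2\Big)^{p/2}\lesssim(R\cdot R^3)^{p/2-1}\sum_I\int|v_I|^p|\omega|^2,$$
and likewise for $v'$. Sum over the cubes and integrate in the frozen variable. Since $-p/2+4(p/2-1)=5/4$ and $\|P_IU_S\|_p\lesssim\|P_IU\|_p$, this proves (2.5).

*Step 3: induction.* If $|I_0|=1/H$, rescaling by (2.1), which preserves $r$, gives
$$\|P_{I_0}U\|_p^p\le N(Ha,b)\Big(\sum_{I\subset I_0,\,|I|=a}\|P_IU\|_p^p+\sum_{|J|=b}\|P_{I_0}Q_JU\|_p^p\Big).$$
Sum over $I_0$, using (2.2) on the last term. Treating the other terms of (2.4) and (2.5) in the same way yields
$$N(a,b)\le C_1\big(N(Ha,b)+N(a,Hb)\big)+C_H'R^{5/4}N(Ra,b),$$
with $C_1$ absolute.

Choose $H$ with $2C_1H^{-\varepsilon}\le\frac12$, and then $R$ with $C_H'R^{-\varepsilon}\le\frac12$. Induction on $\log_2(1/(ab))$ gives $N(a,b)\le R^{p-1}(ab)^{-\varepsilon}a^{-5/4}$. The cases $\max(a,b)>1/R$ are covered by (2.3). ∎

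We need this inequality in other coordinates. Define the embedding
$$\mathbf c:\mathbb T^2\to\mathbb C^2=\mathbb R^4,\qquad\mathbf c(\phi,\theta)=(e^{i(\phi-\theta)},e^{-i\theta}).$$

**Corollary 2.2.** *Let $0<\rho\le a\le1$ and $\lambda>0$. Let $U_\ell\in L^2(\mathbb R^4)$ be finitely many functions with labels $(\phi_\ell,\theta_\ell)\in\mathbb T^2$. Suppose $\widehat U_\ell$ is supported in an $O(\lambda\rho)$-neighbourhood of $\{r\mathbf c(\phi_\ell,\theta_\ell):r\sim\lambda\}$. Let $\mathcal I$ and $\mathcal J$ be partitions of $\mathbb T$ into arcs of length $\sim a$ and $\sim\rho$, respectively. Then*
$$\Big\|\sum_\ell U_\ell\Big\|_p^p\lesssim_\varepsilon\rho^{-\varepsilon}\Big(a^{-5/4}\sum_{I\in\mathcal I}\Big\|\sum_{\phi_\ell\in I}U_\ell\Big\|_p^p+a^{-15/4}\sum_{J\in\mathcal J}\Big\|\sum_{\phi_\ell-2\theta_\ell\in J}U_\ell\Big\|_p^p\Big).$$

*Proof.* If $\rho\gtrsim a$, this is Hölder's inequality, so assume that $\rho/a$ is small. A partition of unity with $O(1)$ terms reduces us to estimating $m(D)\sum U_\ell$. Here $m$ is a bump function on a ball centred on the cone, with radius a small fixed multiple of $\lambda$.

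Rotating the two complex coordinates translates the labels. After such a rotation and a dilation, the centre of the ball is $\frac32\mathbf c(0,0)$. Only labels near $(0,0)$ then contribute.

With $\psi=\phi-2\theta$ we have $\mathbf c=(e^{i(\psi+\phi)/2},e^{i(\psi-\phi)/2})$. The linear isomorphism
$$(\xi,\xi')\mapsto\tfrac12\big(\operatorname{Re}(\xi+\xi'),\ \operatorname{Im}(\xi-\xi'),\ \operatorname{Im}(\xi+\xi'),\ \operatorname{Re}(\xi'-\xi)\big)$$
sends this point to $\cos\frac\phi2\cos\frac\psi2\,(1,\alpha,\beta,\alpha\beta)$, where $\alpha=\tan\frac\phi2$ and $\beta=\tan\frac\psi2$. Shift $\alpha$ and $\beta$ by $\frac12$ using (2.1). On the Fourier support of $m(D)U_\ell$ we now have
$$\alpha=\tfrac12+\tan\tfrac{\phi_\ell}2+O(\rho),\qquad\beta=\tfrac12+\tan\tfrac{\psi_\ell}2+O(\rho),\qquad|h|\le C\rho.$$

Apply Proposition 2.1 with powers of two $a'\sim a$ and $b\sim\rho/a$ such that $a'b\ge C\rho$. Each $P_{I'}m(D)$ annihilates all but $O(1)$ of the sums indexed by $\mathcal I$. Each $Q_{J'}m(D)$ annihilates all but $O(1/a)$ of the sums indexed by $\mathcal J$. Conversely, each sum survives only $O(1)$ projections of the corresponding type. Hölder's inequality therefore costs a further factor $a^{1-p}=a^{-5/2}$ in the second term. ∎

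## 3. The geometry of horizontal circles

Identify $\mathbb H^1$ with $\mathbb C\times\mathbb R$, with
$$B(x,y)=x\wedge y=\operatorname{Im}(\bar xy)=\langle ix,y\rangle .$$
For $z=(x,u,t)\in\mathcal Z=\mathbb H^1\times(0,\infty)$, the circle with centre $(x,u)$ and radius $t$ is
$$\gamma(z,\phi)=\big(x+te^{i\phi},\ u+x\wedge te^{i\phi}\big).$$
For a fixed $\eta=(\eta',\tau)\in\mathbb C\times\mathbb R$,
$$\partial_\phi(\eta\cdot\gamma)=t\langle\eta'+i\tau x,ie^{i\phi}\rangle,\qquad\nabla_z(\eta\cdot\gamma)=\big(\eta'-it\tau e^{i\phi},\ \tau,\ \langle\eta'+i\tau x,e^{i\phi}\rangle\big).$$
The nonzero vectors orthogonal to $\partial_\phi\gamma$ are therefore the positive multiples of
$$n(z,\phi,\theta)=\Big(e^{i\phi}\cos\theta-ix\frac{\sin\theta}t,\ \frac{\sin\theta}t\Big),\qquad\theta\in\mathbb T.$$
Define the linear isomorphism $L_z(\xi,\tau,\sigma)=(\xi+i\tau x,\ \sigma-it\tau)$ from $\mathbb C\times\mathbb R^2$ to $\mathbb C^2$. Substitution gives
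$$L_z\big((D_z\gamma)^Tn\big)=\mathbf c(\phi,\theta).\tag{3.1}$$

Define $\pi_1:\mathcal Z\times\mathbb T^2\to\mathbb R^3\times S^2$ by $\pi_1(z,\phi,\theta)=(\gamma,n/|n|)$, and put
$$\mathcal RF(z,\psi)=\int_{\mathbb T}F\big(\pi_1(z,\psi+2\theta,\theta)\big)\,d\theta.$$

**Lemma 3.1.** *The map $\pi_1$ is a submersion. If $K\subset\mathcal Z$ is compact and $1<s<\infty$, then $\|\mathcal RF\|_{L^s(K\times\mathbb T)}\lesssim\|F\|_r$ for all $r<s$ sufficiently close to $s$.*

*Proof.* Over a point $(y,v)\in\mathbb C\times\mathbb R$, apply the linear isomorphism $(\eta',\tau)\mapsto(\eta'+i\tau y,\tau)$. At $\gamma(z,\phi)$ it sends $n$ to $(e^{i(\phi+\theta)},t^{-1}\sin\theta)$. So, in suitable coordinates on the target,
$$\pi_1=(\gamma,\ \phi+\theta,\ t^{-1}\sin\theta).$$
For fixed $(t,\phi)$, the map $(x,u)\mapsto\gamma$ is a diffeomorphism. The last two components depend only on $(t,\phi,\theta)$ and have rank two. Thus $\pi_1$ is a submersion.

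Now use the coordinates $(x,u,t,\psi,\theta)$, with $\phi=\psi+2\theta$. The fibres of $\pi_2=(z,\psi)$ are tangent to $V=\partial_\theta$. For $e\in\mathbb C$, let $X_e=\langle e,\nabla_x\rangle+(x\wedge e)\partial_u$. Put $X=X_{e^{i\psi}}$ and $Y=X_{ie^{i\psi}}$. Then
$$[X,Y]=2\partial_u,\qquad[\partial_\psi,X]=Y,\qquad[\partial_\psi,Y]=-X.$$
Define
$$E_1=t\partial_t-tX,\qquad E_2=-3\partial_\psi-tY+t^2\partial_u,\qquad W=\sin\theta\,V+\cos\theta\,E_1+\sin\theta\,E_2.$$
We have $Wt=t\cos\theta$, $W\theta=\sin\theta$ and $W\phi=-\sin\theta$. Hence $W$ annihilates $\phi+\theta$ and $t^{-1}\sin\theta$. Also
$$Wx=-te^{i(\phi-\theta)}=-W(te^{i\phi}),\qquad Wu=x\wedge Wx+t^2\sin\theta.$$
It follows that $W(x+te^{i\phi})=0$ and
$$W(u+x\wedge te^{i\phi})=t^2\sin\theta+Wx\wedge te^{i\phi}=0.$$
So $W$ is a nowhere vanishing field tangent to the fibres of $\pi_1$.

Let $\mathfrak D$ be the $C^\infty$-module generated by $V,W$ and their iterated brackets. It is closed under brackets. Since
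$$[V,W]=\cos\theta\,V-\sin\theta\,E_1+\cos\theta\,E_2,$$
it contains $E_1$ and $E_2$. Next,
$$[E_1,E_2]=(-tY+2t^2\partial_u)-3tY+2t^2\partial_u=4E_3,\qquad E_3:=t^2\partial_u-tY.$$
Thus $\mathfrak D$ contains $\partial_\psi=(E_3-E_2)/3$, then $X=t^{-1}[\partial_\psi,E_3]$, and then $Y=[\partial_\psi,X]$. From $E_3$ and $E_1$ we obtain $\partial_u$ and $\partial_t$. Together with $\partial_\theta$, these fields span every tangent space. Theorem B and duality finish the proof. ∎

## 4. Local smoothing on $\mathbb H^1$

For $\chi\in C^\infty(\mathbb T)$, let $\mathcal Af(z)=\int_{\mathbb T}f(\gamma(z,\phi))\chi(\phi)\,d\phi$.

**Proposition 4.1.** *For every compact $K\subset\mathcal Z$ there is $c>0$ with the following property. If $\lambda\ge1$ and the Euclidean Fourier transform of $f$ is supported in $\{\lambda/2\le|\eta|\le2\lambda\}$, then*
$$\|\mathcal Af\|_{L^p(K)}\le C_{K,\chi}\,\lambda^{-1/p-c}\big(\|f\|_p+\|f\|_2\big).$$

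*Proof.* We may assume that $\lambda$ is large. Apply Lemma 3.1 to a compact neighbourhood of $K$ with $s=p-1$. Fix $r<s$ so close to $s$ that $q:=rp'\ge2$. Since $sp'=p$,
$$\kappa:=p/q-1=s/r-1\in(0,3/4].$$
Set
$$\varepsilon=\kappa/640,\qquad\rho=\lambda^{-1/2+\varepsilon},\qquad a=\lambda^{-\kappa/8}.$$
Call a function *negligible* if its $L^2$ and $L^\infty$ norms are $O_N(\lambda^{-N})\|f\|_2$ for every $N$. Only $\lambda^{O(1)}$ such errors will occur.

**Step 1: decomposition.** Write $f=\sum_\nu f_\nu$ using a standard smooth partition of frequency space into sectors of aperture $\sim\rho$. Here $\nu$ runs over a maximal $\rho$-separated subset of $S^2$. Let $(\chi_y)_{y\in\rho\mathbb Z^3}$ be a compactly supported smooth partition of unity at scale $\rho$. For $w=(y,\nu)$, put $f_w=\chi_yf_\nu$.

On the annulus, the sector multipliers have bounded overlap and uniformly integrable kernels. Hence
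$$\sum_w\|f_w\|_2^2\lesssim\|f\|_2^2,\qquad\sum_w\|f_w\|_p^p\lesssim\|f\|_p^p.\tag{4.1}$$
Majorize $|\chi_y|$ by $|\omega_y|$, where $\omega_y=\omega((\cdot-y)/\rho)$ and $\widehat\omega\in C_c^\infty$. Since $\rho^{-1}\le\lambda\rho$, the Fourier support of $\omega_yf_\nu$ has volume $O(\lambda^3\rho^2)$. Bernstein's inequality gives
$$\Big(\sum_w\|f_w\|_p^2\Big)^{1/2}\lesssim(\lambda^3\rho^2)^{\frac12-\frac1p}\Big(\sum_{y,\nu}\|\omega_yf_\nu\|_2^2\Big)^{1/2}\lesssim(\lambda^3\rho^2)^{\frac12-\frac1p}\|f\|_2.$$
Combining this with (4.1) by Hölder's inequality,
$$\Big(\sum_w\|f_w\|_p^q\Big)^{p/q}\lesssim(\lambda^3\rho^2)^\kappa\big(\|f\|_p+\|f\|_2\big)^p.\tag{4.2}$$

Let $\phi$ run over equally spaced points of $\mathbb T$ with spacing $\sim\rho$. Split $\chi=\sum_\phi\chi^\phi$ smoothly at this scale, and correspondingly $\mathcal A=\sum_\phi\mathcal A^\phi$. Let $z$ run over a maximal $\rho$-separated subset of $K$. Let $\Psi_z$ be a bump function at scale $\rho$, equal to $1$ on the ball of radius $\rho$ about $z$.

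**Step 2: localization.** Call $(z,\phi,w)$ *incident* if
$$\operatorname{dist}\big(\pi_1(z,\phi,\theta),w\big)\le C_0\rho$$
for some $\theta$, where $C_0$ is a large constant. Fix one such $\theta$, and call $(\phi,\theta)$ the *label* of the triple. Up to a constant factor,
$$\Psi_z\mathcal A^\phi f_w(z')=\iint\widehat{f_\nu}(\eta)\,e^{i\eta\cdot\gamma(z',\phi')}\,\Psi_z(z')\chi^\phi(\phi')\chi_y(\gamma(z',\phi'))\,d\phi'\,d\eta.\tag{4.3}$$
Derivatives of the amplitude of order $k$ in $(z',\phi')$ are $O(\rho^{-k})$. Those of the phase are $O(\lambda)$. Also $\|\widehat{f_\nu}\|_1\lesssim\lambda^{3/2}\|f\|_2$.

The function (4.3) vanishes unless $|\gamma(z,\phi)-y|\lesssim\rho$. If this holds and the triple is not incident, then $|\nu\cdot\partial_\phi\gamma(z,\phi)|$ exceeds a large multiple of $\rho$. The $\phi'$-derivative of the phase is then $\gtrsim\lambda\rho$ in size. Each integration by parts gains $(\lambda\rho^2)^{-1}=\lambda^{-2\varepsilon}$, so (4.3) is negligible.

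If the triple is incident, (3.1) shows that the $z'$-gradient of the phase lies within $O(\lambda\rho)$ of the segment
$$\{\varrho\,L_z^{-1}\mathbf c(\phi,\theta):\varrho\sim\lambda\}.$$
At distance $\Delta\ge C\lambda\rho$ from this segment, integration by parts in $z'$ bounds the Fourier transform of (4.3) by $C_N(\rho\Delta)^{-N}\lambda^{3/2}\|f\|_2$.

Apply to (4.3) a smooth multiplier that equals $1$ on the $C\lambda\rho$-neighbourhood of the segment and is adapted to a comparable box. Call the result $U_{z,\phi,w}$. It differs from (4.3) by a negligible function, and
$$\|U_{z,\phi,w}\|_e\lesssim\|\Psi_z\mathcal A^\phi f_w\|_e\lesssim\rho^{1+1/e}\|f_w\|_e\qquad(e=2,\,p).\tag{4.4}$$
The last bound is Minkowski's inequality: $\phi'$ and $t$ range over intervals of length $O(\rho)$, and $(x,u)\mapsto\gamma$ preserves Lebesgue measure.

We record two counting facts.

(a) For fixed $z$, each $\rho$-ball in $\mathbb T^2$ contains the labels of $O(1)$ incident triples. This is because the label determines $w$ up to $O(\rho)$. Consequently, for fixed $z$, the Fourier boxes of the $U_{z,\phi,w}$ have bounded overlap.

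(b) Each $w$ belongs to $O(\rho^{-1})$ incident triples. Indeed, $\pi_1$ is a submersion, so the preimage of an $O(\rho)$-ball has volume $O(\rho^5)$ in the compact region concerned. Distinct pairs $(z,\phi)$ give disjoint balls of volume $\sim\rho^6$ in that preimage.

Take partitions $\mathcal I,\mathcal J$ as in Corollary 2.2.

**Step 3: the first ruling.** Put $\mathcal A^I=\sum_{\phi\in I}\mathcal A^\phi$. Up to a negligible function, $\Psi_z\mathcal A^If$ is the sum of the $U_{z,\phi,w}$ with $\phi\in I$. By (a), (4.4), (b) and (4.1),
$$\sum_{z,I}\|\Psi_z\mathcal A^If\|_2^2\lesssim\rho^3\rho^{-1}\|f\|_2^2=\rho^2\|f\|_2^2 .$$
The same proof works for Fourier support in $\{\lambda/4\le|\eta|\le4\lambda\}$. Trivially, $\|\Psi_z\mathcal A^If\|_\infty\lesssim a\|f\|_\infty$. Inserting a smooth annular multiplier and interpolating gives
$$\sum_{z,I}\|\Psi_z\mathcal A^If\|_p^p\lesssim a^{3/2}\rho^2\|f\|_p^p.\tag{4.5}$$

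**Step 4: the second ruling.** Normalize $\|f\|_p+\|f\|_2=1$. Let $S(z,J)$ be the set of pairs $(\phi,w)$ such that $(z,\phi,w)$ is incident and its label satisfies $\phi-2\theta\in J$. Put
$$V_{z,J}=\sum_{S(z,J)}U_{z,\phi,w},\qquad g_w=\|f_w\|_p^{p'}.$$
By (a),
$$\|V_{z,J}\|_p\lesssim\Big(\sum_{S(z,J)}\|U_{z,\phi,w}\|_p^{p'}\Big)^{1/p'}.$$
To see this, insert smooth multipliers for slightly larger boxes and interpolate between the bounds $\ell^2(L^2)\to L^2$ and $\ell^1(L^\infty)\to L^\infty$. With (4.4), we obtain
$$\|V_{z,J}\|_p^p\lesssim\rho^{p+1}\Big(\sum_{S(z,J)}g_w\Big)^s=\rho^2\Big(\rho\sum_{S(z,J)}g_w\Big)^s.$$

On $\mathbb R^3\times S^2$, define $F=\sum_wg_w1_{\{\operatorname{dist}(\cdot,w)\le C\rho\}}$ with $C$ large. Suppose $|z'-z|<\rho/2$ and $\psi\in J$. If $(\phi,w)\in S(z,J)$ has label $(\phi,\theta)$, then
$$F\big(\pi_1(z',\psi+2\theta',\theta')\big)\ge g_w\qquad\text{for }|\theta'-\theta|<\rho.$$
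These $\theta'$-intervals have bounded overlap, by (a) and the relation $\phi=\psi+2\theta+O(\rho)$. Therefore
$$\rho\sum_{S(z,J)}g_w\lesssim\mathcal RF(z',\psi).$$
As $(z,J)$ varies, the sets of such $(z',\psi)$ are disjoint and have measure $\sim\rho^5$. Lemma 3.1 and (4.2) give
$$\sum_{z,J}\|V_{z,J}\|_p^p\lesssim\rho^{-3}\|F\|_r^s\lesssim\rho^{-3}\Big(\rho^5\sum_w\|f_w\|_p^q\Big)^{p/q}\lesssim\rho^2(\lambda^3\rho^7)^\kappa.\tag{4.6}$$

**Step 5: conclusion.** For each $z$, apply Corollary 2.2 after the linear change of frequency variables $L_z$. Sum over $z$ and use (4.5) and (4.6). Since $\lambda^3\rho^7=\lambda^{-1/2+7\varepsilon}$,
$$\|\mathcal Af\|_{L^p(K)}^p\lesssim\rho^{2-\varepsilon}\Big(a^{1/4}+a^{-15/4}\lambda^{-\kappa/2+7\varepsilon\kappa}\Big)\lesssim\lambda^{-1-\kappa/32+10\varepsilon}=\lambda^{-1-\kappa/64}.\qquad∎$$

**Corollary 4.2.** *There is $c_1\in(0,1)$ such that, for $f\in C_c^\infty(\mathbb H^1)$,*
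$$\int_{\mathbb H^1}\|t\mapsto A_tf(g)\|_{C^{0,c_1}([1/2,3])}^p\,dg\lesssim\|f\|_p^p .$$

*Proof.* By left invariance and a covering of bounded overlap, we may restrict $g$ and the support of $f$ to fixed compact sets. Then $\|f\|_2\lesssim\|f\|_p$. Let $f=\sum_{k\ge0}f_k$ be the Euclidean Littlewood–Paley decomposition. The estimate for $f_0$ is trivial.

Since $\partial_t\gamma=(e^{i\phi},x\wedge e^{i\phi})$, the function $\partial_tA_tf_k$ is a finite sum of terms $\mathcal A(\partial f_k)$ with locally bounded coefficients. By Proposition 4.1, both $A_tf_k$ and $2^{-k}\partial_tA_tf_k$ have local space-time $L^p$ norm $O(2^{-k(1/p+c)})\|f\|_p$.

For $0<c_1<\min(c,1/p')$, use the one-dimensional Sobolev inequality
$$\|h\|_{C^{0,c_1}}\lesssim2^{k(c_1+1/p)}\big(\|h\|_p+2^{-k}\|h'\|_p\big)$$
and sum over $k$. ∎

## 5. Dyadic pieces on a general two-step group

Now let $G$, $\Sigma$ and $d\ge2$ be arbitrary. Write $\delta_t(x,u)=(tx,t^2u)$, and let $M_{HL}$ be the Hardy–Littlewood maximal operator of $G$ for these dilations.

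In this section we assume that the values of $B$ span $\mathbb R^m$. The skew matrix $\mathsf J=\mathsf J_\tau$ defined by $\langle\mathsf Jx,y\rangle=\tau\cdot B(x,y)$ then satisfies $\|\mathsf J\|\sim|\tau|$. We allow $m=0$, in which case $\mathsf J=0$ and only $l=0$ occurs below.

Let $F$ be the square of the Minkowski functional of $\Sigma$. It is smooth away from $0$ and homogeneous of degree two. By the curvature assumption, its Hessian is uniformly positive definite. Polar coordinates give a function $w$, smooth away from $0$ and homogeneous of degree $2-d$, such that
$$\int g(y)w(y)\,dy=\int_0^\infty\!\!\int_\Sigma g(\sqrt s\,\omega)\,d\mu(\omega)\,ds.$$

We fix three cutoffs.

* Let $\chi\in C_c^\infty(\mathbb R^d\setminus0)$ equal $w$ on $\{\frac12\le F\le5\}$.
* Let $h_0\in C_c^\infty(-\frac14,\frac14)$ satisfy $\widehat{h_0}(\sigma)=1+O(|\sigma|^{d+1})$. For $j\ge1$, put $h_j(s)=2^jh_0(2^js)-2^{j-1}h_0(2^{j-1}s)$.
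* Let $\varphi\in C_c^\infty(\mathbb R^m)$ be even with integral $1$. Put $\varphi_{j,0}(v)=2^{jm}\varphi(2^jv)$ and, for $l\ge1$, $\varphi_{j,l}=\varphi_{j+l,0}-\varphi_{j+l-1,0}$.

For $j,l\ge0$, $n\in\mathbb Z$ and $s\in[1,4]$, define
$$K_s(y,v)=\chi(y)\,h_j(F(y)-s)\,\varphi_{j,l}(v),$$
$$T_{n,s}f(g)=\int_Gf(g\cdot\delta_{2^n}k)K_s(k)\,dk,\qquad M_{j,l}f=\sup_{n,s}|T_{n,s}f|.$$
Summing $T_{n,s}f$ over $l$ and then over $j$ gives $A_{2^n\sqrt s}f$. Hence
$$Mf\le\sum_{j,l\ge0}M_{j,l}f.\tag{5.1}$$

We have $\|K_s\|_1\lesssim1$, and $\int K_s=0$ unless $j=l=0$. Moreover,
$$\operatorname{supp}K_s\subset\{|y|\lesssim1,\ |v|\lesssim2^{-j-l}\},\qquad|K_s|+2^{-j-l}|\nabla K_s|\lesssim2^j2^{(j+l)m}.\tag{5.2}$$
In particular, $M_{0,0}f\lesssim M_{HL}f$.

**Proposition 5.1.** $\|M_{j,l}f\|_2\lesssim2^{-j(d-2)/2}\,2^{-l}\|f\|_2$.

*Proof.* We may assume $(j,l)\ne(0,0)$. For a kernel $k$ on $\mathbb R^d$, put
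$$\mathcal W[k]g(x)=\int g(y)e^{i\langle\mathsf Jx,y\rangle}k(y-x)\,dy.$$

**Step 1: an oscillatory integral.** Uniformly for $\tilde\chi$ in a bounded subset of $C_c^\infty(\mathbb R^d\setminus0)$,
$$\|\mathcal W[\tilde\chi e^{i\sigma F}]\|_{2\to2}^2\lesssim(1+|\sigma|)^{2-d}(1+|\sigma|+\|\mathsf J\|)^{-2}.\tag{5.3}$$
Indeed, put $z=x-x'$. The kernel of $\mathcal W\mathcal W^*$ at $(x,x')$ vanishes unless $|z|\lesssim1$. It is an oscillatory integral in $y$ with phase
$$\Phi=\sigma\big(F(y-x)-F(y-x')\big)+\langle\mathsf Jz,y\rangle.$$
Uniform convexity and $\langle\mathsf Jz,z\rangle=0$ give $|\langle\nabla_y\Phi,z\rangle|\gtrsim|\sigma||z|^2$. Also $|\mathsf Jz|\le|\nabla_y\Phi|+C|\sigma||z|$. Hence
$$|\nabla_y\Phi|\gtrsim|\sigma||z|+|\mathsf Jz|.$$
Higher derivatives of $\Phi$ are $O(|\sigma||z|)$ on the support of the amplitude. Integration by parts bounds the kernel by $C(1+(1+|\sigma|)|z|+|\mathsf Jz|)^{-d-1}$.

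The integral of this bound is $\lesssim\prod_\nu(1+|\sigma|+s_\nu)^{-1}$, where $s_1,\dots,s_d$ are the singular values of $\mathsf J$. The largest singular value of a skew matrix occurs at least twice, so Schur's test proves (5.3).

**Step 2: a single scale.** Call $h$ *admissible* if
$$|\widehat h(\sigma)|\lesssim\min(\xi^d,\xi^{-1}),\qquad\xi=2^{-j}(1+|\sigma|).$$
The functions $h_j$, $2^{-j}h_j'$ and $4^{-j}h_j''$ are admissible. For $j\ge1$, so is $2^j$ times the compactly supported primitive of $h_j$.

Put $k_s=\tilde\chi\,h(F-s)$, and define $R_n:L^2(\mathbb R^d)\to L^2(\mathbb R^d\times[1,4])$ by
$$R_ng(x,s)=\mathcal W\big[2^{-nd}k_s(2^{-n}\cdot)\big]g(x).$$
A dilation turns $R_n$ into $R_0$ with $\mathsf J$ replaced by $4^n\mathsf J$. By Plancherel in $s$,
$$\|R_0g\|_2^2\lesssim\int|\widehat h(\sigma)|^2\,\|\mathcal W[\tilde\chi e^{i\sigma F}]g\|_2^2\,d\sigma.$$
The right side of (5.3) is at most $\min(1,\xi)^{-d}\,2^{-jd}(1+2^{-j}\|\mathsf J\|)^{-2}$. For admissible $h$, it follows that
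$$\|R_n\|\lesssim\Theta\,(1+2^{-j}4^n|\tau|)^{-1},\qquad\Theta:=2^{-j(d-1)/2}.\tag{5.4}$$

**Step 3: summing the scales.** Use the inequality
$$\sup_{[1,4]}|b|^2\lesssim2^j\int_1^4\big(|b|^2+|2^{-j}b'|^2\big)\,ds,$$
replace the supremum over $n$ by a sum, and apply Plancherel in the central variable. It then suffices to prove, for $\tilde\chi=\chi$ and $h\in\{h_j,2^{-j}h_j'\}$, that
$$\sum_n|\widehat{\varphi_{j,l}}(4^n\tau)|^2\,\|R_ng\|_2^2\lesssim4^{-l}\Theta^2\|g\|_2^2\tag{5.5}$$
uniformly in $\tau$.

Put $x_n=2^{-j-l}4^n|\tau|$. If $l\ge1$, then $|\widehat{\varphi_{j,l}}(4^n\tau)|\lesssim\min(x_n^2,1)$. So (5.5) follows from (5.4) and
$$\sum_n\min(x_n^4,1)(1+2^lx_n)^{-2}\lesssim4^{-l}.$$
If $l=0$, the terms with $x_n>1$ are summable by (5.4) as well.

There remain the terms with $l=0$, $j\ge1$ and $4^n|\tau|\le2^j$. Let $D_\nu=\partial_\nu+i(\mathsf Jy)_\nu$, which is formally skew-adjoint. Integration by parts gives
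$$\mathcal W[k]D_\nu=\mathcal W\big[-\partial_\nu k+i(\mathsf Jy)_\nu k\big].\tag{5.6}$$
By (5.4) and scaling, $\|R_nD_\nu\|\lesssim2^{j-n}\Theta$ for the $n$ under consideration.

Let $H$ be the compactly supported primitive of $h$, and put $q_s=-\chi H(F-s)/(2F)$. For $s\in[1,4]$ we have $\chi=w$ near the support of $q_s$. Since $w/F$ is homogeneous of degree $-d$ and $y\cdot\nabla F=2F$, we get $-\operatorname{div}(yq_s)=k_s$. As $\langle\mathsf Jy,y\rangle=0$, (5.6) yields
$$\mathcal W[k_s]=\sum_\nu\mathcal W[y_\nu q_s]D_\nu.$$
The function $2^jH$ is admissible. After scaling, we therefore have $R_n=2^{n-j}\sum_\nu R_n^{(\nu)}D_\nu$ with $\|R_n^{(\nu)}\|\lesssim\Theta$. For $n\le n'$ in our range, this gives
$$\|R_nR_{n'}^*\|\le2^{n-j}\sum_\nu\|R_n^{(\nu)}\|\,\|R_{n'}D_\nu\|\lesssim2^{-|n-n'|}\Theta^2.$$
Schur's test for the operator matrix $(R_nR_{n'}^*)$ completes the proof of (5.5). ∎

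**Proposition 5.2.** $|\{M_{j,l}f>\alpha\}|\lesssim(1+l)\,2^j\alpha^{-1}\|f\|_1$.

*Proof.* With $C_*$ a large constant, put
$$\mathcal B_r=\{|y|<2^{-j}r,\ |v|<2^{-j}r^2\},\qquad\mathcal B_r^*=\{|y|<C_*r,\ |v|<C_*2^{-j}r^2\}.$$
The sets $\mathcal B_r$ are symmetric. They satisfy $\mathcal B_r\mathcal B_r\subset\mathcal B_{Cr}$ and $|\mathcal B_{2r}|=2^{d+2m}|\mathcal B_r|$, uniformly in $j$. So the Calderón–Zygmund decomposition [S2, Chapter I, §4] holds for their left translates, with uniform constants.

Apply it at height $\Lambda=2^{j(d-1)}\alpha$. We get $f=f_0+\sum b_i$, where $b_i$ has integral zero and is supported in $g_i\mathcal B_{r_i}$, and
$$\|f_0\|_2^2\lesssim\Lambda\|f\|_1,\qquad\sum\|b_i\|_1\lesssim\|f\|_1,\qquad\sum|\mathcal B_{r_i}|\lesssim\Lambda^{-1}\|f\|_1.$$
By Proposition 5.1,
$$|\{M_{j,l}f_0>\alpha/2\}|\lesssim\alpha^{-2}2^{-j(d-2)}\Lambda\|f\|_1=2^j\alpha^{-1}\|f\|_1.$$
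Also $\sum|\mathcal B_{r_i}^*|\lesssim2^{jd}\Lambda^{-1}\|f\|_1=2^j\alpha^{-1}\|f\|_1$. By left translation and dyadic dilation, it remains to show that
$$\int_{G\setminus\mathcal B_r^*}M_{j,l}b\lesssim(1+l)2^j\|b\|_1\tag{5.7}$$
when $\frac12<r\le1$, $\operatorname{supp}b\subset\mathcal B_r$ and $\int b=0$.

If $n\le0$, then $T_{n,s}b$ is supported in $\mathcal B_r^*$, by (5.2) and the group law.

If $0<n\le l$, we use
$$\big\|\sup_s|T_{n,s}b|\big\|_1\le\big\|\sup_s|K_s|\big\|_1\|b\|_1\lesssim2^j\|b\|_1.$$

If $n>l$, the cancellation of $b$ gives
$$\big\|\sup_s|T_{n,s}b|\big\|_1\le\int|b(k)|\int\sup_s\big|K_s(g\cdot\delta_{2^{-n}}k)-K_s(g)\big|\,dg\,dk.$$
On the support of the integrand, the Euclidean distance from $g$ to $g\cdot\delta_{2^{-n}}k$ is $O(2^{-j-n})$. By (5.2), the inner integrand is $O(2^{l-n}2^j2^{(j+l)m})$, and it is supported in a set of measure $O(2^{-(j+l)m})$. The whole expression is therefore $O(2^{j+l-n})\|b\|_1$.

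Summing over $n$ proves (5.7). ∎

## 6. Proofs of the theorems

### Proof of Theorem 1

It suffices to show that
$$|\{Mf>\alpha\}|\lesssim\alpha^{-p_d}\|f\|_1\qquad(f\in C_c^\infty,\ |f|\le1,\ 0<\alpha<1).\tag{6.1}$$
Monotone approximation then gives the restricted weak type bound for open sets, and outer regularity gives it for Borel sets. Since $p_d>1$, this is equivalent to the stated Lorentz space bound.

Central variables in a complement of the span of the values of $B$ enter only as parameters. Inequality (6.1) can be integrated in those parameters, so we may work in the setting of Section 5.

Let $1<q<2$. Marcinkiewicz interpolation between Propositions 5.1 and 5.2 gives
$$\|M_{j,l}\|_{q\to q}\lesssim(1+l)\,2^{-2l/q'}\,2^{j(1-d/q')}.$$
Thus $M_j=\sum_lM_{j,l}$ has $L^q$ norm $O(2^{j(1-d/q')})$.

We finish with Bourgain's summation argument [B1]. Since $d\ge3$, we can choose $1<q_0<p_d<q_1<2$. Estimate $\sum_{j\le N}M_jf$ in $L^{q_0}$ and $\sum_{j>N}M_jf$ in $L^{q_1}$. By (5.1) and Chebyshev's inequality,
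$$|\{Mf>\alpha\}|\lesssim\sum_{i=0,1}\alpha^{-q_i}\,2^{N(d-(d-1)q_i)}\|f\|_1.$$
Choosing $2^{N(d-1)}\sim\alpha^{-1}$ gives (6.1). ∎

### Proof of Theorem 2

**Boundedness for $p>2$.** We use the decomposition of Section 5 with $d=2$ and $m=1$. Write $p_0=7/2$, and let $(j,l)\ne(0,0)$. We have
$$T_{0,s}f=\int h_j(s'-s)\,A_{\sqrt{s'}}\tilde f\,ds',$$
where $\tilde f$ is the convolution of $f$ with $\varphi_{j,l}$ in the central variable. For $j\ge1$, the function $h_j$ has integral zero and support of length $O(2^{-j})$. Corollary 4.2 and dilation therefore give
$$\big\|\sup_s|T_{n,s}f|\big\|_{p_0}\lesssim2^{-c_1j}\|f\|_{p_0}\tag{6.2}$$
uniformly in $n$ and $l$.

To combine the scales, fix $\Phi\in C_c^\infty(\mathbb H^1)$ with integral $1$, and let
$$\Pi_nf(g)=\int f(g\cdot\delta_{2^n}k)\Phi(k)\,dk.$$
The operators $\Delta_n=\Pi_n-\Pi_{n+1}$ are convolutions with dilates of one test function of integral zero. They satisfy the standard bound $\|\Delta_n\Delta_{n'}^*\|_{2\to2}\lesssim2^{-|n-n'|}$. Almost orthogonality and interpolation with $L^\infty$ give
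$$\sum_n\|\Delta_nf\|_{p_0}^{p_0}\lesssim\|f\|_{p_0}^{p_0}.\tag{6.3}$$

Let $L=4(j+l)$. We claim that
$$|T_{n,s}(f-\Pi_{n-L}f)|+|T_{n,s}\Pi_{n+L}f|\lesssim2^{-j-l}M_{HL}f.\tag{6.4}$$
By dilation, take $n=0$. The first operator has a kernel with bounded support and size $O(2^{-L}\|\nabla K_s\|_\infty)$, which is $O(2^{-j-l})$ by (5.2). Since $\int K_s=0$, the second has a kernel of size $O(2^{-L}2^{-4L})$, supported in the $\delta_{2^L}$-dilate of a fixed ball. The homogeneous dimension is $4$, so (6.4) follows.

Apply (6.2) to the remaining part $\Pi_{n-L}f-\Pi_{n+L}f=\sum_{-L\le i<L}\Delta_{n+i}f$. Bound the supremum over $n$ by the $\ell^{p_0}$ norm and use (6.3). With (6.4), this gives
$$\|M_{j,l}\|_{p_0\to p_0}\lesssim(1+j+l)\,2^{-c_1j}.$$
Proposition 5.1 gives $\|M_{j,l}\|_{2\to2}\lesssim2^{-l}$, and trivially $\|M_{j,l}\|_{\infty\to\infty}\lesssim1$.

Interpolate first between $2$ and $p_0$, and then with $\infty$. For every $2<p<\infty$ we obtain $c_p>0$ such that
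$$\|M_{j,l}\|_{p\to p}\lesssim2^{-c_p(j+l)}.$$
Summing in (5.1) proves that $M$ is bounded on $L^p$. The case $p=\infty$ is trivial.

**Failure for $p\le2$.** Let $M_{\mathbb R^2}$ be the Euclidean circular maximal operator. Let $E\subset\mathbb R^2$ be bounded and open, and put $\tilde E=E\times(-2R,2R)$.

If $|x|\le N$ and $x+t\omega\in E$, then $|x\wedge t\omega|=|x\wedge(x+t\omega)|\le C_EN$. So, for $R>C_EN$,
$$M1_{\tilde E}(x,u)=M_{\mathbb R^2}1_E(x)\qquad(|x|\le N,\ |u|<R).$$
Suppose $M$ were of restricted weak type $(2,2)$. Applying that inequality to $\tilde E$, dividing by $R$ and letting $N\to\infty$ would give the same property for $M_{\mathbb R^2}$. This contradicts [STW].

In particular, $M$ is unbounded on $L^2$. By interpolation with $L^\infty$, it is also unbounded on $L^p$ for every $p<2$. ∎
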